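# The Brauer–Manin obstruction for integral points of cubic hypersurfaces in many variables

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $f$ be a cubic polynomial in $n$ variables with integer coefficients. Assume that it is nondegenerate, which means that no linear change of coordinates makes a variable disappear. If $f=0$ has a solution in integers, it has one in each ring $\mathbb Z_p$. Davenport and Lewis [DL] began the study of the converse for large $n$.

For homogeneous equations, having many variables is enough: a cubic form in ten variables has a nontrivial zero [BBGW]. For inhomogeneous equations no number of variables is enough. Watson's equation
$$(2x_1-1)(1+x_1^2+\dots+x_n^2)+x_1x_2=0$$
has $p$-adic solutions for all $p$ when $n$ is large, and has no integral solution.

The positive results therefore involve the cubic part $C$ of $f$. Most are stated in terms of the least codimension $h$ of a rational subspace on which $C$ vanishes. The local–global principle was proved for $h\ge17$ in [DL], for $n\geq 15$ and $4\le h\le n-3$ by Watson [W3], and for $h\ge14$ by Bernert [Be]. Browning and Heath-Brown [BH] proved it for nonsingular $C$ and $n\ge10$. For $n\ge 16$ this leaves $h\le3$, which is where the counterexamples lie. Watson noticed that a supplementary necessary condition appears for small $h$ [W1], and he studied equations which reduce to quadratic ones [W2].

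We give a complete description of the failures of the local–global principle, and of strong approximation, for $n\ge16$, with no hypothesis on $C$ (Theorem 6.1). They have three sources.

* The polynomial $f$ may be constant on a hyperplane.
* Its restriction to a hyperplane may be a norm from a cyclic field of degree 2 or 3. One cyclic algebra then gives an integral Brauer–Manin obstruction in the sense of [CTX1].
* It may have one of two explicit definite shapes, in which a real inequality confines the solutions.

For all other $f$, the integral solutions are dense in the product of the local ones. If $C$ is irreducible, the Brauer–Manin obstruction is the only one (Corollary 6.2). The new content of the theorem concerns $h\le 3$. The method also treats $4\le h\le n-3$, so we do not use [W3], and the circle method enters only through [Be]. We do not settle the problem for $n\le15$.

The exceptional shapes are defined in §1. In §2 we find linear sections which keep their local points. In §3 we solve equations $A[v]=P(x)$, where the quadratic form $A$ may be definite, by strong approximation in spinor groups. These tools handle $2\le h\le n-3$ in §4. The case $h=1$ occupies §5. There all the relevant hyperplane sections may be ellipsoids, and we move a smaller ellipsoid along a parabola instead. The main theorem is proved in §6. In §7 we give examples, and we note that its conditions can be checked by an algorithm.

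## 1. Notation; the exceptional shapes and the reciprocity condition

Let $\mathcal A$ be the ring of finite adèles of $\mathbb Q$. For a quadratic form $A$ we write $A[v]$ for its values and $A(v,w)$ for the bilinear form with $A(v,v)=A[v]$.

Let $F$ be a polynomial over $\mathbb Q$ and $Y$ the affine hypersurface $F=0$. A point of $Y(\mathcal A)$ is *nonsingular* if each component is a nonsingular zero of $F$. We say that $F$ has the *approximation property* if every open subset of $Y(\mathcal A)$ containing a nonsingular point meets $Y(\mathbb Q)$. This property is preserved by polynomial automorphisms of affine space and by adding variables on which $F$ does not depend.

A nonzero polynomial over a field of characteristic zero is *split* if it has an absolutely irreducible factor of multiplicity one over that field. A quadratic polynomial whose quadratic part has rank at least 3 is split. A polynomial of degree at most 3 which is not split is either constant or a product of linear factors over the algebraic closure. Over $\mathbb Q$, it is therefore one of the following:

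* a constant;
* $c\lambda^2$ or $c\lambda^3$, with $\lambda$ linear;
* an irreducible polynomial $cN_{K/\mathbb Q}(\lambda)$, with $\lambda$ linear over a field $K$ of degree 2 or 3.

Linear polynomials are allowed constant terms.

**Throughout the paper $f\in\mathbb Q[x_1,\dots,x_n]$ is a nondegenerate polynomial of degree 3, and $n\ge16$.** Nondegeneracy means that $v\mapsto\partial_vf$ is injective, so it persists over extensions of $\mathbb Q$. We write $X$ for the hypersurface $f=0$. A *null space* is a rational subspace on which $C$ vanishes, and $h=h(C)$ is the least codimension of a null space.

**Lemma 1.1.** *There is at most one hyperplane over $\overline{\mathbb Q}$ on which $f$ is constant or a product of linear factors.*

*Proof.* Suppose that $\ell=0$ and $\ell'=0$ are two such hyperplanes. Consider the vectors $v$ which are parallel to both and are killed by the linear parts of all the factors. They form a subspace of codimension at most 8. For such $v$, the polynomial $\partial_vf$ has degree at most 2 and vanishes on both hyperplanes, so it is a constant multiple of $\ell\ell'$. Hence $n\le9$. ∎

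**Definition 1.2.** The shapes (W) and (W′) below are understood up to a rational affine change of coordinates and multiplication of $f$ by a nonzero constant.

**(D)** $f$ is constant on a rational hyperplane. Equivalently, $f=\ell\Phi+c$ with $\ell$ linear, $\Phi$ quadratic and $c\in\mathbb Q$.

**(N)** The restriction of $f$ to a rational hyperplane $\ell=0$ has no rational zero and equals $cN_{K/\mathbb Q}(\lambda)$. Here $K/\mathbb Q$ is cyclic of degree 2 or 3, and $\lambda$ is a nonconstant linear polynomial over $K$.

**(W)** $f=t\,(A[y]+g(t))+r(y)$, where $A$ is positive definite in $n-1$ variables, $g$ and $r$ have degree at most 2, and at least one of the following holds:

* $\deg g\le1$;
* $\deg g=2$ and the leading coefficient of $g$ is positive;
* $\deg r\le1$.

**(W′)** $f=t\,(A[u]+g(t))+w^2+d$, where $A$ is positive definite in $n-2$ variables, $d>0$, and $g$ has degree at most 2 and is bounded below for $t>0$.

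A polynomial of shape (W′) has shape (N) with $\ell=t$. By Lemma 1.1, the shapes (D) and (N) exclude each other, and the hyperplane in (N) is unique. If $f$ is not of shape (D), then it is absolutely irreducible.

Suppose that $f$ has shape (N), and let $\chi$ be a nontrivial character of $\mathrm{Gal}(K/\mathbb Q)$. The cyclic algebra $(\chi,\ell)$ is unramified on the smooth locus of $X$, because $K$ lies in the function field of the divisor $\ell=0$. We make the resulting Brauer–Manin condition explicit.

The coordinates of $\lambda$ in a basis of $K/\mathbb Q$ are rational linear polynomials with no common zero on $\ell=0$. Some linear combination of them therefore equals 1 there. Hence $\ell$ does not vanish on $X(\mathbb Q_p)$ if $p$ is not split in $K$. For almost all such $p$, it takes unit values on $X(\mathbb Z_p)$.

Put $i_p(x)=\mathrm{inv}_p(\chi,\ell(x))$ for these primes, and $i_p=0$ for split primes. For $\varepsilon=\pm1$ set
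$$R_\varepsilon=\Big\{(x_p)\in X(\mathcal A):\ \mathrm{inv}_\infty(\chi,\varepsilon)+\sum_p i_p(x_p)=0\Big\}.$$
These sets are open and closed, and they coincide unless $K$ is imaginary quadratic. By the reciprocity law, a point $x\in X(\mathbb Q)$ lies in $R_\varepsilon$, where $\varepsilon$ is the sign of $\ell(x)$.

An open subset of $X(\mathcal A)$ is *unobstructed* if it is nonempty and, in case $f$ has shape (N), it meets $R_+\cup R_-$.

## 2. Local points on linear sections

The first lemma goes back to Davenport and Lewis [DL].

**Lemma 2.1.** *The nonsingular zeros of $f$ are dense in $X(\mathbb Q_p)$.*

*Proof.* Put a singular zero at the origin. Choose coordinates $(u,w)$ with $f=Q(u)+C(u,w)$, where $Q$ is nondegenerate of rank $\rho$. Give positive weights to $u$ and $w$. If the part of $f$ of lowest weight has a nonsingular zero, then rescaling and Hensel's lemma give nonsingular zeros of $f$ arbitrarily near the origin.

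If $\rho=0$, the form $C$ has a nontrivial zero by the theorem of Demyanov and Lewis. Being nondegenerate, it has a nonsingular zero. If $Q$ is isotropic, use equal weights. There remains the case $1\le\rho\le4$.

If $C(0,w)\ne0$, use the weights $(3,2)$. The lowest part is $Q(u)+C(0,w)$. If $Q(u_0)=\alpha\neq0$ and $C(0,w_0)=\beta\ne0$, it has the nonsingular zero $(\alpha\beta^2u_0,-\alpha\beta w_0)$.

If $C(0,w)=0$ and the part $\sum u_i\Phi_i(w)$ of $C$ which is linear in $u$ is nonzero, use the weights $(2,1)$. The lowest part $Q(u)+\sum u_i\Phi_i(w)$ has a nonsingular zero with $u=0$.

In the remaining case the $\partial f/\partial w_j$ are linearly independent quadratic forms in $u$. This forces $n\le4+10$. ∎

Let $F$ be a polynomial on $\mathbb A^N$ with hypersurface $Y$, let $\Omega\subset Y(\mathcal A)$ be open, and let $\pi:\mathbb A^N\to\mathbb A^b$ be a surjective affine-linear map over $\mathbb Q$. Write $F_\beta$ for the restriction of $F$ to the fibre above $\beta$. A rational point $\beta$, or its fibre, is *admissible* if $\Omega$ contains a nonsingular adelic zero of $F_\beta$.

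The next lemma is a standard form of the fibration method; compare [Sk] and [CTH].

**Lemma 2.2.** *Suppose that $F_\beta$ is split for every point $\beta$ of the scheme $\mathbb A^b$ outside a closed subset $Z$ of codimension at least 2. Suppose that $\Omega$ contains a nonsingular point.*

(i) *The admissible points are Zariski dense in $\mathbb A^b$.*

(ii) *Let $w\in\mathbb Q^b$ be nonzero. For a Zariski dense set of $\beta$, there is an integer $M>0$ such that $\beta+jMw$ is admissible for all $j\in\mathbb Z$.*

*In particular, if $F_\beta$ has the approximation property for all rational $\beta$ in a dense open set, then so has $F$.*

*Proof.* Apply the Lang–Weil estimate on a stratification of $\mathbb A^b\setminus Z$, and then Hensel's lemma. We obtain a nonempty finite set $S$ of primes with the following property: if $p\notin S$ and $\beta\in\mathbb Z_p^b$ does not reduce into $Z$, then $F_\beta$ has a nonsingular integral zero. After enlarging $S$, we may assume that $\Omega$ contains $\prod_{p\in S}\Omega_p\times\prod_{p\notin S}Y(\mathbb Z_p)$, where each $\Omega_p$ is open and contains a nonsingular zero.

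Every component of $Y$ dominates $\mathbb A^b$, since otherwise $F_\beta$ would be zero along a divisor. By generic smoothness, $\Omega_p$ contains a point which is nonsingular on its fibre. The images of such points contain a nonempty open set $O_p\subset\mathbb Q_p^b$.

The variety $\mathbb A^b\setminus Z$ satisfies strong approximation off the real place [CX]. Hence there is a rational $\beta$ which lies in every $O_p$, is integral outside $S$, and does not reduce into $Z$ outside $S$. It is admissible. We may shrink one $O_p$ so as to avoid any given hypersurface, and (i) follows.

For (ii), the image of $Z$ under projection along $w$ is not dense. We may thus choose $\beta$ as above so that the line through $\beta$ in the direction $w$ misses $Z$. This line meets $Z$ modulo only finitely many primes. Take $M$ such that $Mw$ is integral and is divisible by these primes and by high powers of the primes in $S$. ∎

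We now allow one bad hyperplane. This is where the reciprocity condition is used.

**Lemma 2.3.** *Suppose that $f$ is not of shape* (D). *Let $\ell$ be a nonconstant rational linear polynomial such that $f$ is split on $\ell=t$ for every point $t\ne0$ of $\mathbb A^1$. Let $\Omega\subset X(\mathcal A)$ be open and nonempty, and let $\varepsilon=\pm1$. If $f$ has shape* (N) *with respect to $\ell$, assume that $\Omega$ meets $R_\varepsilon$. Then there are admissible values $t$ of $\ell$ with $\varepsilon t$ arbitrarily large.*

*Proof.* Let $r$ be the restriction of $f$ to $\ell=0$. It is not constant. Call a prime $q$ *good* if, for every nonzero $t\in q\mathbb Z_q$, the restriction of $f$ to $\ell=t$ has a nonsingular zero in $\mathbb Z_q^n$. There are three cases.

(a) If $r$ is split, almost all primes are good, by the Lang–Weil estimate and Hensel's lemma.

(b) Suppose that $r$ is not split but has a rational zero. There are then coordinates $(t,\mu,y)$, with $t=\ell$ and at most three variables $\mu$, such that
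$$f=t\,\Phi(t,\mu,y)+r(\mu),\qquad r(0)=0.$$
The polynomial $\Phi(0,0,y)$ is split. Otherwise it would depend on at most two variables, and $f$ on at most $4+4+2$. So for almost all $q$ and all $t\in q\mathbb Z_q$, the polynomial $\Phi(t,0,y)$ has a nonsingular integral zero. Again almost all primes are good.

(c) Otherwise $r=cN_{K/\mathbb Q}(\lambda)$ has no rational zero. For almost all primes $q$ with a factor of degree one in $K$, the reduction of $r$ has a simple linear factor. These primes are good.

In shape (N), replace $\Omega$ by $\Omega\cap R_\varepsilon$. Choose a finite set $S$ such that $\Omega\supset\prod_{p\in S}\Omega_p\times\prod_{p\notin S}X(\mathbb Z_p)\neq\emptyset$. Take it so large that for $p\notin S$ and $t\in\mathbb Z_p^*$ the section $\ell=t$ has a nonsingular integral zero. In shape (N), require also that $K$ is unramified and $i_p$ vanishes on $X(\mathbb Z_p)$ for $p\notin S$.

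By Lemma 2.1, each $\Omega_p$ contains a point which is nonsingular on a section $\ell=t_p\ne0$. Put
$$t_S=\varepsilon\prod_{p\in S}p^{v_p(t_p)}.$$
Consider primes $q$ which are close to the unit $t_p/t_S$ for all $p\in S$. If such a $q$ is good, then $t=t_Sq$ is admissible. In cases (a) and (b), Dirichlet's theorem finishes the proof.

Suppose that we are in case (c) and that $K$ is cyclic. The invariants of $(\chi,t)$ at the places in $S\cup\{\infty\}$ add up to zero, and those outside $S\cup\{q,\infty\}$ vanish. Thus $\mathrm{inv}_q(\chi,t)=0$. Since $v_q(t)=1$, the prime $q$ splits in $K$.

Suppose finally that $K$ is a noncyclic cubic field. Its Galois closure meets any cyclotomic field in a subfield of degree at most 2. By Chebotarev's theorem we may choose $q$ in the given congruence class with Frobenius either trivial or a transposition. Then $q$ has a factor of degree one in $K$. ∎

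**Corollary 2.4.** *Suppose that $f$ is not of shape* (D) *and that $\Omega$ is unobstructed. Let $\pi:\mathbb A^n\to\mathbb A^b$ be surjective and affine-linear. Suppose that $f_\beta$ is split outside $H\cup Z$, where $H$ is empty or a rational hyperplane, and $Z$ is closed of codimension at least 2. Then conclusion* (i) *of Lemma 2.2 holds. So does conclusion* (ii), *provided that $H$ is empty or $w$ is parallel to $H$.*

*Proof.* The set $\Omega$ contains a nonsingular point, by Lemma 2.1 and the Lang–Weil estimate. This settles the case where $H$ is empty.

Otherwise let $t=0$ be an equation of $H$, and put $\ell=t\circ\pi$. Each section $\ell=t\ne0$ is split, since its generic fibre under $\pi$ is split. Lemma 2.3 gives infinitely many admissible sections. For all but finitely many of them, $Z$ has codimension at least 2 in the corresponding hyperplane of $\mathbb A^b$. Apply Lemma 2.2 to each of these sections. ∎

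## 3. Representation of a polynomial by a quadratic form

The results of this section are variants of results in [W2], [CTX2] and [Xu]. The use of an auxiliary prime for definite forms is Kneser's device; see [HKK]. For ternary forms we make the same prime remove the spinor obstruction, as in [CTX1, §7.4].

Let $A$ be a nondegenerate form over $\mathbb Q$ of rank $\rho\ge3$, and let $G=\mathrm{Spin}(A)$. Suppose that the quadric $A[v]=a\ne0$ has a rational point $v^0$. We use the following facts from [CTX1, Theorem 3.3, §5.3 and §5.6].

* If $\rho\ge4$, every adelic point of the quadric is the translate of a rational point by an adelic point of $G$.
* If $\rho=3$, this holds for an adelic point $(\sigma_\nu v^0)$, with $\sigma_\nu\in\mathrm{SO}(A)(\mathbb Q_\nu)$, provided that
$$\prod_\nu\big(\theta(\sigma_\nu),-a\det A\big)_\nu=1.\tag{3.1}$$

Here $\theta$ is the spinor norm, and the product of Hilbert symbols runs over all places.

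**Lemma 3.1.** *Let $S$ be a finite set of primes, containing 2, outside which $A$ is unimodular. Let $U_p\subset\mathbb Q_p^\rho$ be compact and open for $p\in S$, and put $U_p=\mathbb Z_p^\rho$ for $p\notin S$. Let $q\notin S$ be a prime. There is an integer $s$ with the following property.*

*Let $a\in\mathbb Q^*$ be integral outside $S$, and be represented by $A$ over $\mathbb R$ and on $U_p$ for each $p\in S$. Suppose that $v_q(a)\ge s$, and that $v_q(a)$ is odd if $\rho=3$. Then $a=A[v]$ for a rational vector $v$ lying in every $U_p$.*

*Proof.* Let $\prod_pG_p$ be a compact open subgroup of $G(\mathcal A)$ which preserves $\prod_p U_p$. The set $G(\mathbb Q)\backslash G(\mathcal A)/\prod_p G_p$ is finite. Every simple factor of $G$ is isotropic at $q$, so by strong approximation the double cosets have representatives in $G(\mathbb Q_q)$; see [PR, Theorems 5.1 and 7.12]. Thus
$$G(\mathcal A)=G(\mathbb Q)\cdot\Theta\cdot\prod_{p\ne q}G_p$$
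for a compact set $\Theta\subset G(\mathbb Q_q)$. Choose $e\ge0$ with $\Theta\cdot q^e\mathbb Z_q^\rho\subset\mathbb Z_q^\rho$, and put $s=2e$.

For $p\notin S$ the form $A$ represents every element of $\mathbb Z_p$ integrally. We may therefore choose solutions $\xi_p\in U_p$ of $A[\xi_p]=a$, with $\xi_q\in q^e\mathbb Z_q^\rho$. By the Hasse–Minkowski theorem the quadric has a rational point.

If $\rho=3$, we can arrange (3.1). Indeed $\mathrm{SO}(A)(\mathbb Z_q)$ contains an element whose spinor norm is a nonsquare unit. Applying it to $\xi_q$ changes the sign of the product, because $v_q(a)$ is odd.

Hence $(\xi_p)=g\,v$ with $v$ rational and $g\in G(\mathcal A)$. Write $g^{-1}=\gamma\omega\kappa$ according to the decomposition above. The rational vector $\gamma^{-1}v=\omega\kappa\,(\xi_p)$ lies in every $U_p$. ∎

**Proposition 3.2.** *Let $A$ be nondegenerate of rank $\rho\ge3$, and let $P(x)$ be a nonconstant polynomial. If $A$ is definite, assume that the leading form of $P$ takes a value of the same sign as $A$. If $\rho=3$, assume that $P$ is not a constant multiple of a square. Then $A[v]-P(x)$ has the approximation property.*

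*Proof.* Prescribe nonsingular points $(\xi_p,x_p)$ for $p$ in a large finite set $S$. We may assume that $\xi_p\ne0$. If $U_p$ is a small neighbourhood of $\xi_p$, then $P(x)\in A[U_p]$ for all $x$ near $x_p$.

Choose an irreducible factor $P_1$ of $P$, of odd multiplicity if $\rho=3$. Choose a smooth closed point of $P_1=0$ at which the other factors do not vanish. Let $q\notin S$ be a large prime which splits completely in its residue field. By Hensel's lemma, there is a nonempty open set of $q$-adic integral points $x$ on which $v_q(P(x))$ is constant, at least $s$, and odd if $\rho=3$.

There is a rational $x$ which satisfies these conditions at $S\cup\{q\}$ and is integral elsewhere. It may be taken far out in any given open real cone, so we may assume that $A$ represents $P(x)$ over $\mathbb R$. Now apply Lemma 3.1. ∎

**Proposition 3.3.** *Let $F$ be a quadratic polynomial whose quadratic part $A$ has rank at least 5. Suppose that $A$ is indefinite, or that $\partial_eF\ne0$ for some $e$ in the kernel of $A$. Then $F$ has the approximation property.*

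*Proof.* In the second case the quadric is an affine space. Otherwise we reduce to an equation $A[v]=a$ with $A$ nondegenerate. For $a\ne0$ this is the theorem of Eichler and Kneser; see [CTX1, Theorem 6.1]. For $a=0$, Meyer's theorem gives $A=x_1x_2+A'$ with $A'$ of rank at least 3. We then apply Lemma 2.2 to the projection to $x_1$. ∎

**Lemma 3.4.** *Suppose that a cubic polynomial equals $\psi[F_1,\dots,F_k]$, where $\psi$ is a quadratic form and $\deg F_i\le2$. Then its cubic part has $h\le k$.*

*Proof.* The cubic part is $2\psi(F^{(2)},F^{(1)})$, where $F^{(j)}$ is the vector of homogeneous parts of degree $j$. It vanishes on the subspace $F^{(1)}=0$. ∎

## 4. Cubic equations with a rational plane at infinity

In this section and the next, $f$ is not of shape (D), and $\Omega\subset X(\mathcal A)$ is an unobstructed open set.

Let $V$ be a null space. The restriction of $f$ to a coset $x+V$ has degree at most 2. Its quadratic part $Q_x$ is a form on $V$ which depends affine-linearly on $x$. We call the generic rank of $Q_x$ the *rank of $V$*. Put
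$$W=\{w:\ Q_{x+w}=Q_x\}.$$
This is a subspace which contains $V$.

**Proposition 4.1.** *Suppose that there is a null space of dimension 2 on which all the forms $Q_x$ vanish. Then $\Omega$ meets $X(\mathbb Q)$. This applies if some null space $V$ has rank at most $\dim V-2$.*

*Proof.* In suitable coordinates,
$$f=y_1a_1(u)+y_2a_2(u)+g(u).$$
The polynomials $a_1,a_2$ have degree at most 2, and they are linearly independent by nondegeneracy. Their greatest common divisor therefore has degree at most 1. Outside $a_1=a_2=0$, the fibres of the projection to $u$ are affine lines. Corollary 2.4 gives the first assertion.

For the second, choose a rational $x_0$ at which the rank is maximal. Every $Q_x$ vanishes on the kernel of $Q_{x_0}$. Otherwise $Q_{x_0}+\eta(Q_x-Q_{x_0})$ would have larger rank for small $\eta\neq 0$. ∎

We assume from now on that Proposition 4.1 does not apply. In particular, every null space $V$ has rank at least $\dim V-1$.

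**Proposition 4.2.** *Suppose that either $\dim V\ge6$ and $C|_W\ne0$, or $\dim V=3$ and $h(C|_W)\ge5$. Then $\Omega$ meets $X(\mathbb Q)$.*

*Proof.* Let $\pi$ be the projection along $W$. Every $f_\beta$ has cubic part $C|_W$.

If $C|_W$ is split, then so is every $f_\beta$. Indeed, exactly one geometric factor of $f_\beta$ has its leading form divisible by a given simple, absolutely irreducible factor of $C|_W$.

If $C|_W$ is not split, it is a product of conjugate linear forms, and all of them vanish on $V$. A nonsplit $f_\beta$ is a product of linear polynomials with these linear parts, so it has $Q_\beta=0$. This happens for at most one $\beta$, and that point is rational.

In both cases Corollary 2.4 applies. It remains to prove the approximation property for a general fibre. Write that fibre as
$$F=A[v]+\sum_i v_iL_i(x)+g(x),\qquad v\in V,\quad\deg L_i\le2.$$

Suppose for a moment that $A$ is nondegenerate. Completing the square gives
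$$F=A[v+E(x)]-P(x),\qquad P=A[E]-g,\qquad\deg E\le2.\tag{4.1}$$
If $A$ is definite, the sign condition of Proposition 3.2 holds. Indeed, if $E$ has a nonzero quadratic part $E^{(2)}$, then the leading form of $P$ is $A[E^{(2)}]$. If it has none, then $P$ has degree 3, because $C|_W\ne0$.

*The case $\dim V\ge6$.* Here $A$ has rank at least 5. If $A$ is indefinite, or if $\partial_eF\ne0$ for some $e\in\ker A$, we project to $x$ and use Lemma 2.2 and Proposition 3.3. Otherwise $F$ does not depend on the kernel. We discard it and apply Proposition 3.2 to (4.1).

*The case where $V$ has dimension 3 and rank 3.* If $P$ were a constant multiple of a square, Lemma 3.4 would give $h(C|_W)\le4$. So Proposition 3.2 applies.

*The case where $V$ has dimension 3 and rank 2.* We first show that the forms $Q_x$ have a common kernel. Choose a basis $e_1,e_2,e_3$ such that $e_3$ spans the kernel of one form of rank 2. By the argument in Proposition 4.1, every form in the linear span of the $Q_x$ has a matrix
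$$\begin{pmatrix}Q'&b\\ b^{\mathsf T}&0\end{pmatrix}.$$
Its determinant is zero, so $b^{\mathsf T}\mathrm{adj}(Q')\,b=0$.

Expanding this identity at the chosen form shows that the vectors $b$ are all isotropic for one nondegenerate binary form. If they are not all zero, we may therefore assume that $b=(b_1,0)$ throughout. Then $b_1^2Q'_{22}=0$ identically, so all the forms vanish on $\langle e_2,e_3\rangle$. This has been excluded.

Thus $e_3$ is a common kernel vector. The polynomial $a=\partial_{e_3}f$ is nonzero, and a general fibre has the shape
$$F=v_3\,a(x)+A'[v'+E(x)]-P(x),$$
with $A'$ a nondegenerate binary form, $a\ne0$ and $\deg P\le 4$.

Suppose that $a$ and $P$ have a common irreducible factor $\delta$. Then $F=A'[v'+E]+\delta F_1$ for some polynomial $F_1$. If $\deg\delta=2$, Lemma 3.4 gives $h(C|_W)\le4$. If $\deg\delta=1$, the same lemma, applied on the hyperplane $\delta=0$, gives $h(C|_W)\le3$. Hence $a$ and $P$ are coprime.

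The fibres of the projection to $x$ are split outside $a=P=0$. They are affine planes where $a\ne0$. Lemma 2.2 completes the proof. ∎

**Proposition 4.3.** *Suppose that $6\le\dim V\le n-2$ and $W=V$. Then $\Omega$ meets $X(\mathbb Q)$.*

*Proof.* Project along $V$ onto $\mathbb A^b$, where $b\ge2$. The linear map
$$w\longmapsto Q'_w=Q_{\beta+w}-Q_\beta$$
is injective, and the generic rank of $Q_\beta$ is at least 5.

Let $H$ be the union of the components of codimension one of the locus where $Q_\beta$ has rank at most 2. If $H$ had degree at least 2, a general point of $\mathbb A^b$ would lie on a line joining two points of $H$. The generic rank would then be at most 4. So $H$ is empty or a rational hyperplane, and Corollary 2.4 applies. By Proposition 3.3, it is enough to find an admissible point at which the form is indefinite of rank at least 5.

Suppose that $H$ is empty. A real vector space of quadratic forms of dimension at least 2 contains an indefinite form, as one sees by joining a nonzero form to its negative without passing through 0. Choose a rational $w$ with $Q'_w$ indefinite. Choose $\beta$ as in Lemma 2.2(ii), with $Q_\beta$ of rank at least 5. Then $\beta+jMw$ has the required properties for large $j$.

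Suppose that $H$ is a hyperplane. Choose a rational $w\ne0$ parallel to $H$, and choose $\beta$ in the same way. The form $Q'_w$ has rank 1 or 2. Since $Q_\beta$ has rank at least 5, it does not vanish on $\ker Q'_w$. Take $v_1\in\ker Q'_w$ with $Q_\beta[v_1]\ne0$, and take $v_2$ with $Q'_w[v_2]\ne0$. For $j$ large and of the appropriate sign, $Q_\beta+jMQ'_w$ takes opposite signs at $v_1$ and $v_2$. ∎

**Theorem 4.4.** *If $2\le h\le n-3$, every unobstructed open set meets $X(\mathbb Q)$.*

*Proof.* Suppose that $n-h\ge6$, and take $V$ of dimension $n-h$. Either $C|_W\ne0$, or $W=V$ by maximality. Apply Proposition 4.2 or Proposition 4.3.

Suppose that $n-h\le5$, and take $V$ of dimension 3. Then $\dim W\ge n-6\ge10$, while every null space has dimension at most 5. Thus $h(C|_W)\ge5$, and Proposition 4.2 applies. ∎

## 5. Cubic equations with reducible cubic part

We begin with the construction which takes the place of an indefinite section.

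**Proposition 5.1.** *Suppose that, after a polynomial change of coordinates,*
$$f=t\,(A[y]+g(t))+r(y).$$
*Here $A$ is positive semidefinite, and $r$ is a quadratic polynomial with quadratic part $B$. Suppose that some section $t=t_0\ne0$ is admissible. Suppose that there are a rational subspace $I$ of dimension 5 and a rational vector $e$ such that*
$$A|_I\text{ is definite},\qquad B|_I=0,\qquad B(e,I)=0,\qquad B[e]\ne0.$$
*Assume one of the following:*

(a) *$g$ has degree 2 and negative leading coefficient;*

(b) *$A[e]=0$, $r>0$ everywhere, $t_0>0$, and $g(t)\to-\infty$ as $t\to+\infty$.*

*Then $\Omega$ meets $X(\mathbb Q)$.*

*Proof.* On the section $t=t_0$, project along $I$. All the fibres have quadratic part $t_0A|_I$, so they are split. By Lemma 2.2 there is an admissible coset of $I$ on which $r$ is not identically zero.

The restriction of $r$ to this coset has degree at most 1. It is therefore constant along a subspace $\Lambda\subset I$ of dimension 4. A second application of Lemma 2.2 gives an admissible coset $y_0+\Lambda$ with $r(y_0)\ne0$.

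Let $k$ be a new variable, and put
$$z=-r(y_0)/t_0,\qquad t(k)=-r(y_0+ke)/z.$$
The polynomial $t(k)$ has degree 2, and $t(0)=t_0$. For $v\in\Lambda$ we have $r(y_0+ke+v)=r(y_0+ke)$. Hence
$$f\big(t(k),\,y_0+ke+v\big)=t(k)\,F(k,v),$$
where
$$F(k,v)=A[y_0+ke+v]+g(t(k))-z.$$
We obtain a morphism from the hypersurface $F=0$ to $X$. The inverse image of $\Omega$ contains a nonsingular adelic point with $k=0$.

Complete the square in $v$. This gives $F=A[v+E(k)]-P(k)$, where $E$ takes values in $\Lambda$ and
$$P(k)=z-g(t(k))-\mu(k),\qquad\deg\mu\le2.$$
In case (a), $P$ has degree 4 and positive leading coefficient. In case (b), the vector $e$ lies in the kernel of $A$, so $\mu$ is constant; moreover $t(k)\to+\infty$. In both cases $P(k)\to+\infty$ with $k$. Apply Proposition 3.2 with $\rho=4$. ∎

**Lemma 5.2.** *Let $A,B$ be rational forms in $m\ge15$ variables. Suppose that $A$ is positive definite and that $B$ is not a multiple of $A$. Then there is $\tau\in\mathbb Q$ such that $B-\tau A$ admits a pair $(I,e)$ as in Proposition 5.1.*

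*Proof.* Let $\alpha_1\le\dots\le\alpha_m$ be the eigenvalues of $B$ relative to $A$. We claim that $[\alpha_5,\alpha_{m-4}]$ contains a rational number $\tau$. This is clear if the endpoints differ. If they agree, that eigenvalue has multiplicity at least 7, while all the others have multiplicity at most 4. It is then rational.

Let $d$ be the dimension of the kernel of the nonzero form $B-\tau A$. If $d\ge5$, take $I$ inside the kernel, and take for $e$ any vector on which the form does not vanish.

If $d<5$, the nondegenerate part has rank $m-d$ and real Witt index at least $5-d$. Repeated use of Meyer's theorem splits off $5-d$ rational hyperbolic planes. The orthogonal complement has rank $m-10+d\ge5$. Let $I$ be spanned by the kernel and by one isotropic vector from each plane, and choose $e$ in the complement. ∎

**Theorem 5.3.** *Suppose that $h=1$ and that $f$ has none of the shapes* (D), (W), (W′). *Then every unobstructed open set meets $X(\mathbb Q)$.*

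*Proof.* Choose coordinates $(t,y)$ such that $t=0$ is a null space. Then
$$f=(tA+B)[y]+b(t)\cdot y+G(t),\qquad\deg b\le2,\quad\deg G\le3.$$
If $A=0$, then $W=\mathbb Q^n$ and Proposition 4.2 applies. Assume that $A\ne0$.

The generic rank of $tA+B$ is at least $n-2$. Hence the rank is at most 2 for at most one value of $t$, and that value is rational. After a translation we may assume that all the sections $t\ne0$ are split. By Lemma 2.3, and after replacing $t$ by $-t$ if necessary, there are arbitrarily large positive admissible values of $t$.

If $tA+B$ is indefinite for large $t$, we conclude by Proposition 3.3. Otherwise, changing the sign of $f$ if necessary, we may assume that it is positive semidefinite for all large $t$. Then $A$ is positive semidefinite.

Suppose that $tA+B$ has a kernel vector $e\neq0$ for a large rational $t$. The linear function $t'\mapsto(t'A+B)[e]$ is nonnegative near $t$ and vanishes at $t$, so it vanishes identically. By semidefiniteness, $e$ lies in the kernels of both $A$ and $B$. Now $\partial_ef=b(t)\cdot e$ is a nonzero polynomial, and Proposition 3.3 applies again.

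We may thus assume that $tA+B$ is positive definite for large $t$.

*First case: $A$ is definite.* A substitution $y\mapsto y+y_0+ty_1$ makes $b(t)$ constant. Then
$$f=t\,(A[y]+g(t))+r(y),\qquad \deg g\le 2.$$
Translating $t$ preserves this shape and changes $B$ by an arbitrary rational multiple of $A$. Since $f$ is not of shape (W), the polynomial $g$ has degree 2 and negative leading coefficient, and $B$ is not a multiple of $A$. Translate $t$ as in Lemma 5.2, and apply Proposition 5.1(a).

*Second case: $A$ is singular.* The form $B$ is positive definite on $\ker A$. So $tA+B$ is indefinite for large negative $t$. We are done unless Lemma 2.3 is unavailable for $\varepsilon=-1$.

In that event, $f$ has shape (N) with respect to $t$, and $K$ is imaginary quadratic. The two coordinates of $\lambda$ have no common zero, so their linear parts are linearly dependent. Hence
$$f(0,y)=c\,(w^2+d),$$
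where $w$ is a linear polynomial in $y$ and $d>0$. In particular $B$ has rank 1. It follows that $c>0$ and that $\ker A$ is a line on which $w$ is not constant.

Divide $f$ by $c$, and choose coordinates $y=(u,w)$ in which $A$ is a definite form in $u$. After translating $u$ by a linear function of $t$, we have
$$f=tA[u]+w^2+d+2t\,b_1(t)\,w+t\,g_0(t),$$
with $\deg b_1\le1$ and $\deg g_0\le2$. Put $w'=w+tb_1(t)$ and $g=g_0-tb_1^2$. Then
$$f=t\,(A[u]+g(t))+w'^2+d.$$
If $g$ were bounded below for $t>0$, then $b_1$ would be constant and $f$ would have shape (W′). So $g(t)\to-\infty$. Apply Proposition 5.1(b), with $I$ in the space of the variables $u$ and with $e$ in the direction of $w'$. ∎

## 6. The main theorem

We use the following result of Bernert [Be].

> If an integral cubic polynomial has $h\ge14$ and has zeros in every $\mathbb Z_p$, then it has an integral zero.

**Theorem 6.1.** *Let $f\in\mathbb Z[x_1,\dots,x_n]$ be a nondegenerate cubic polynomial, with $n\ge16$.*

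(i) *If $f$ has none of the shapes* (D), (N), (W), *then $X(\mathbb Q)$ is dense in $X(\mathcal A)$. In particular, $X(\mathbb Z)$ is dense in $\prod_pX(\mathbb Z_p)$, and the integral Hasse principle holds.*

(ii) *If $f$ has shape* (N), *but neither shape* (W) *nor shape* (W′), *then the closure of $X(\mathbb Q)$ in $X(\mathcal A)$ is $R_+\cup R_-$.*

(iii) *If $f$ has shape* (W′), *then the closure of the set of rational points with $t<0$ is $R_-$. The integral points with $t>0$ lie on finitely many hyperplanes.*

(iv) *If $f$ is irreducible and has shape* (D) *or* (W), *then $X(\mathbb Z)$ is not Zariski dense in $X$.*

*For the shapes* (D) *and* (W), *finding the integral points reduces effectively to solving finitely many single equations of degree at most 2. The same holds for the points with $t>0$ in shape* (W′).

*Proof.* (i) and (ii). We saw in §1 that in shape (N) the rational points lie in the closed set $R_+\cup R_-$. We must show that every unobstructed open set contains a rational point. For $h\le n-3$, this is Theorem 4.4 or Theorem 5.3.

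Otherwise $h\ge n-2\ge14$. A basis of open sets of $X(\mathcal A)$ is cut out by the sets $a+M\widehat{\mathbb Z}^n$, with $a\in\mathbb Q^n$ and $M\ge1$. Apply Bernert's theorem to an integral multiple of $f(a+Mx)$.

(iii) The sections with $t<0$ are indefinite quadrics of rank $n-1$. The first assertion follows from Lemma 2.3 and Proposition 3.3.

For the rest of the proof, note that in rational affine coordinates the integral points form a translate of a lattice. A polynomial with rational coefficients therefore has bounded denominators on them. If it is bounded on a set of integral points, it takes only finitely many values there.

In shape (W′), a solution with $t>0$ has $A[u]+g(t)<0$. If $g$ is not constant, this bounds $t$. If $g$ is constant, it bounds $u$. Fixing the bounded coordinates leaves an equation of degree at most 2.

(iv) Suppose that $f=\ell\Phi+c$. If $c=0$, the equation is $\ell=0$ or $\Phi=0$. If $c\ne0$, then $\ell$ takes finitely many values on $X(\mathbb Z)$, and each value gives a quadratic equation.

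Suppose that $f$ has shape (W). Bounded values of $t$ give finitely many equations of degree at most 2. For the other values put $z=A[y]+g(t)$, so that $tz=-r(y)$. For large $|t|$ we have
$$|z|\le\tfrac12A[y]+O(1),\qquad\text{and hence}\qquad A[y]\le-2g(t)+O(1).$$

If $g$ has degree 2 and positive leading coefficient, this is impossible. If $\deg g\le1$, it gives $|y|^2=O(|t|)$. If $\deg r\le1$, it gives $|y|=O(|t|)$. In both of the latter cases $z=-r(y)/t$ is bounded. The integral points therefore lie in finitely many proper closed subsets
$$A[y]+g(t)=z_0,\qquad tz_0+r(y)=0.$$

If $\deg r\le1$, the second equation has degree at most 1. If $\deg g=1$, the first equation eliminates $t$, leaving one quadratic equation with congruence conditions. If $g$ is constant, then $y$ is bounded. Linear equations and congruence conditions are removed by substitution. All the bounds used are computable. ∎

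The shapes (D), (W) and (W′) all have reducible cubic part. Hence:

**Corollary 6.2.** *Let $f$ be as in Theorem 6.1, with cubic part irreducible over $\mathbb Q$. The integral Brauer–Manin obstruction is the only obstruction to the Hasse principle and to strong approximation for $f=0$. It can occur only in shape* (N), *and it is then given by the single algebra $(\chi,\ell)$.*

## 7. Some examples; checking the conditions

### 7.1. A cyclic cubic obstruction

Consider the equation
$$(7x_1+2)(x_3x_4+x_5x_6+\dots+x_{15}x_{16})=x_2^3+x_2^2-2x_2-1.$$
It is soluble in every $\mathbb Z_p$, since $7x_1+2$ can be made a unit. It has $h=2$ and shape (N), with $K$ the real cubic subfield of $\mathbb Q(\zeta_7)$.

Every prime divisor of the right-hand side is 7 or is congruent to $\pm1$ modulo 7. So $7x_1+2$ cannot divide it, and there is no integral solution.

### 7.2. Reciprocity against a real inequality

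The equation
$$(4x_1+1)(1+x_3^2+\dots+x_n^2)+x_2^2+1=0$$
has shape (W′) and is soluble in every $\mathbb Z_p$. Over $\mathbb R$ the factor $4x_1+1$ must be negative. Its absolute value is then congruent to 3 modulo 4, so it cannot divide $x_2^2+1$.

### 7.3. Equations of shape (W)

Watson's equation, quoted in the introduction, has this shape. The next family shows that the reduction to quadratic equations in Theorem 6.1 cannot be avoided.

Let $r(y)$ be any integral quadratic polynomial in $n-1$ variables. Choose an integer $N$ such that $3|r(y)|<N(1+|y|^2)$ for all real $y$, and put
$$f=N(2t+1)\,(|y|^2-t)+r(y).$$
This polynomial has shape (W). At an integral point with $t\ne|y|^2$, the first term has absolute value at least $N(1+|y|^2)/3$. To see this, treat the cases $|t|\ge|y|^2/2$ and $|t|<|y|^2/2$ separately. Thus the integral zeros of $f$ correspond exactly to those of $r$.

### 7.4. Checking the conditions

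The conditions of Theorem 6.1 are effective.

**Corollary 7.1.** *There is an algorithm which decides whether a nondegenerate cubic equation in at least 16 variables has an integral solution.*

*Proof.* Siegel [Si] gave an algorithm for a single quadratic equation. Enumerate the integral points of affine space, the moduli $M$, and the presentations of $f$ in the shapes of Definition 1.2. If there is a solution, it will be found.

If there is none, Theorem 6.1 shows that one of the following holds.

1. There is no solution modulo some $M$.
2. The polynomial has shape (D) or (W), and the associated quadratic equations are insoluble.
3. It has shape (N), and $\prod_pX(\mathbb Z_p)$ misses $R_+\cup R_-$.
4. It has shape (W′), the product misses $R_-$, and the quadratic equations for $t>0$ are insoluble.

Each of these statements implies insolubility, and each has a finite verification. In (3) and (4), only a computable finite set of primes contributes to the sum of invariants. By compactness, there is a modulus $M$ such that every solution modulo $M$ determines these invariants and violates the reciprocity condition. ∎
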